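\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sep}{\mathsf{sep}}
\newcommand{\lab}{\mathsf{lab}}
\newcommand{\cost}{\mathsf{cost}}

\begin{document}
\title{A Superlinear Lower Bound for Measurable Sample Compression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sample compression conjecture states that every class of VC dimension $d$ has a compression scheme of size $O(d)$. We prove that the conjecture is false for measurable schemes, which are the schemes covered by the usual proof that compression implies generalization. For every large $d$ we construct a Borel class on $[0,1]$, of VC dimension at most $d$, for which every measurable scheme keeps $\Omega(d^{5/4}/\log^{5/2}d)$ examples. The scheme may be improper and unstable, and it may use any finite amount of side information. The main ingredient is a finite ordered class. This class also shows that the method behind the recent near-quadratic upper bound, a majority vote of representatives under an arbitrary order, cannot reach linear size. The conjecture for finite classes remains open.
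\end{abstract}

\section{Introduction}

A class of VC dimension $d$ realizes $O(m^d)$ patterns on $m$ points. Much of VC theory looks for the structure behind this count. Moran and Rashtchian~\cite{MR} study an algebraic explanation: the monomials of the shattered sets span all functions on the class. Sample compression, introduced by Littlestone and Warmuth~\cite{LW}, offers a combinatorial one: each pattern can be recovered from a few of its own entries. For the shattering extremal classes that appear in~\cite{MR}, $d$ entries suffice~\cite{MW}. Floyd and Warmuth~\cite{FW,War} conjectured that $O(d)$ entries suffice for every class.

Moran and Yehudayoff~\cite{MY} proved an upper bound of $2^{O(d)}$. Cai et al.~\cite{Cai} recently improved it to $O(d^2\log^2d)$. The known superlinear lower bounds restrict the combinatorial behavior of the scheme. Stable schemes can require $\Omega(d^2)$ examples~\cite{BCIM,HS1}, on classes that have ordinary schemes of size $O(d)$. Proper schemes can require $2^{\Omega(d)}$ examples~\cite{HS2}. Without such restrictions, no class is known to require more than $d$ labeled examples (see~\cite{Cai}).

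We prove a polynomially superlinear lower bound whose only assumption is that the reconstruction map is measurable. This assumption is already present when compression is used for learning. The generalization bound of~\cite{LW} conditions on the retained examples and integrates over the others, and this step needs measurability. Our class also satisfies the usual measurability assumptions of VC theory. We do not settle the conjecture for finite classes. By compactness~\cite{BL}, that version is equivalent to the one that permits non-measurable reconstruction.

The proof has a finite part and an infinite part. The finite part builds an ordered class of small VC dimension with the following property. For every set $T$ of about $d^{5/4}$ points, there is one further point on which the first concept with any given pattern on $T$ is wrong. The infinite part glues copies of this class along a profinite free group. The result is tree-like on every finite set, which keeps the VC dimension small. It also carries an invariant probability measure, which defeats measurable schemes by averaging.

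Section~\ref{sec:results} states the results. Section~\ref{sec:ordered} constructs the ordered class, and Section~\ref{sec:borel} derives the lower bound. The appendices prove three auxiliary lemmas.

\subsection{Preliminaries}

Logarithms are to base two. A class $C\subseteq\{0,1\}^X$ \emph{shatters} a finite set if it realizes every pattern on that set. Its \emph{VC dimension} is the largest size of a shattered set. A \emph{sample} is the restriction of a member of $C$ to a finite set, and an \emph{example} is a point together with its label.

\begin{defn}
A class is {\bf Borel} if it can be written as $\{h_\omega:\omega\in\Omega\}$, where $X$ and $\Omega$ are standard Borel spaces and $(\omega,x)\mapsto h_\omega(x)$ is a Borel map.
\end{defn}

\begin{defn}
A {\bf compression scheme of size $k$} for $C$ consists of a finite set $I$ of messages and a reconstruction map $\rho$. The map takes a message and a sequence of at most $k$ examples, and returns a function $X\to\{0,1\}$. For every sample $S$, there must be a message and a sequence of at most $k$ examples of $S$ on which the output of $\rho$ agrees with all of $S$. The scheme is {\bf measurable} if the value of the output at $x$ is a universally measurable function of the examples and $x$ jointly.
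\end{defn}

\noindent
Borel maps are universally measurable. We do not charge for the message, and we place no condition on how the message and the examples are chosen.

\section{Our Results}\label{sec:results}

\subsection{Measurable Compression Schemes}

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that the following holds for every sufficiently large $d$. There is a Borel class on $[0,1]$ of VC dimension at most $d$ for which every measurable compression scheme has size at least
\[ c\,\frac{d^{5/4}}{\log^{5/2}d}. \]
\end{theorem}

Measurability alone does not prevent compression. The scheme of~\cite{MY} outputs a majority vote of concepts that are consistent with given subsamples. For a Borel class these concepts can be selected measurably~\cite[Theorem 18.1]{Kechris}, so there is always a measurable scheme of size $2^{O(d)}$.

Our proof uses the axiom of choice only through dependent choice. It therefore applies in Solovay's model~\cite{Solovay}, where every map between standard Borel spaces is universally measurable. In that model the conjecture, stated for arbitrary domains, is false with no condition on the scheme.

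\subsection{Ordered Classes}

The combinatorial core is the following theorem. The symbol $*$ is a third label, which will mark the few places where two samples are allowed to conflict.

\begin{theorem}\label{thm:ordered}
Let $n$ be sufficiently large and let $k=\lfloor n^5/3000\rfloor$. There is a finite set $Y$ with $|Y|>k$, and a linearly ordered family $\G\subseteq\{0,1,*\}^Y$ containing the zero function, with the following properties.
\begin{enumerate}
\item Each $g\in\G$ takes the value $*$ at most $4n^3$ times.
\item The family $\G$ has $2^{O(n^4\log^2n)}$ restrictions to any set of at most $k^3$ points.
\item For every $k$-element set $T\subseteq Y$ there is a point $y_T\in Y\setminus T$ such that, whenever $g\in\G$ has $g(y_T)=0$, some earlier $g'\in\G$ agrees with $g$ on $T$ and has $g'(y_T)=*$.
\end{enumerate}
\end{theorem}

\subsection{Majority Votes of Representatives}

Fix a linear order on a finite class. The \emph{representatives} of a set $W$ of points are the first concepts realizing the various patterns on $W$. Cai et al.~\cite{Cai} prove their upper bound by showing that, for an arbitrary order, every sample contains a set $W$ of size $O(d^2\log^2d)$ such that a weighted majority vote of its representatives agrees with the sample. The exponent in this statement cannot be lowered below $5/4$.

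\begin{corollary}
For every sufficiently large $d$ there is a finite ordered class of VC dimension at most $d$ that contains the zero concept and has the following property. For every set $W$ of at most $cd^{5/4}/\log^{5/2}d$ points, there is a point on which all representatives of $W$ equal one.
\end{corollary}

\begin{proof}
Replace $*$ by $1$ in Theorem~\ref{thm:ordered}, and order the resulting concepts by their first preimages in $\G$. By property 2 the VC dimension is $O(n^4\log^2n)$. Take $n$ as large as this bound permits, and extend $W$ to a $k$-element set $T$. The first preimage of a representative of $W$ is the first member of $\G$ with its restriction to $T$. By property 3 it is nonzero at $y_T$.
\end{proof}

\paragraph{Borrowed Ideas.}
We use Maurey's sampling argument~\cite{Pisier} and a theorem of Herwig and Lascar~\cite{HL}. Digraphs with no short cycles in which every small set is dominated appear in~\cite{Anb}, and Section~\ref{sec:trees} uses a digraph of this kind. Removing cycles from hypergraphs by means of finite groups is due to Otto~\cite{Otto}; see also~\cite{ABO}. It is a familiar fact in descriptive combinatorics that acyclic graphs can need many colors when the coloring must be definable~\cite{KST,Marks}. Section~\ref{sec:borel} exploits the same phenomenon.

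\section{Constructing the Ordered Class}\label{sec:ordered}

We prove Theorem~\ref{thm:ordered}. Throughout, $n$ is sufficiently large and
\[ M=n^3,\quad P=n^4,\quad \lambda=n^2,\quad \alpha=20/n,\quad \eta=5^{-n},\quad H=60n\lceil\log n\rceil. \]

A member of $\G$ will be, up to a few exceptions, the sign of $V-t$. Here $V$ is a short weighted sum of simple functions and $t$ is a random threshold. The point $y_T$ sees about half of the weight that $T$ sees. So if $V$ is small at $y_T$, we can discard the weight that $T$ does not see and make room for more. The difficulty is to keep the description short after arbitrarily many such steps. This forces us to shrink and round the weights while keeping the labels on $T$. Lemma~\ref{lem:margin} supplies a small margin that pays for both operations.

\subsection{Trees and Margins}\label{sec:trees}

In this section a \emph{tree} is a complete ordered $k$-ary tree of height at most $H$, with node labels in $[k^{H+2}]$. It has fewer than $k^{H+1}$ nodes. Write $u^{(i)}$ for the tree $u$ with its last $i$ levels removed, and write $u'=u^{(1)}$. A tree \emph{contains} $u$ if one of its nodes, together with all of that node's descendants, forms a copy of $u$. Let $B$ be the set of trees of height $H$ whose root label occurs at no other node.

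For a tree $u$ of height less than $H$, define $\phi_u:B\to[0,1]$ by
\[ \phi_u(w)=2^{-i},\quad\text{where $i$ is least such that $w$ contains $u^{(i)}$}, \]
and by $\phi_u(w)=0$ if there is no such $i$. If $\phi_u$ does not vanish on a set $A\subseteq B$, then
\begin{equation}\label{eq:trim}
\phi_u=2^{-i}\phi_{u^{(i)}}\ \text{ on }A,\quad\text{where $i$ is least such that a member of $A$ contains $u^{(i)}$.}
\end{equation}
In particular, when $|A|\le k^3$, the functions $\phi_u$ and the zero function have at most $k^{H+5}$ restrictions to $A$.

Suppose $1\le|A|\le k$. Form a tree $y$ whose root label occurs in no member of $A$, and whose subtrees below the root are the trees $w'$ for $w\in A$, repeated as needed. Fix one such $y$ and call it the \emph{parent} of $A$. Then $y\in B\setminus A$, and the following hold.
\begin{itemize}
\item[(P1)] The function $\phi_{y'}$ vanishes on $A$.
\item[(P2)] We have $\phi_{w'}(y)=1$ for all $w\in A$.
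\item[(P3)] If a member of $A$ contains a tree $u$ of positive height, then $y$ contains $u'$.
\end{itemize}

\begin{lemma}\label{lem:margin}
For every nonempty $A\subseteq B$ with $|A|\le P$ there is a probability distribution $\pi$ on $A$ such that
\[ M\pi(w)-\sum_{v\in A}\pi(v)\phi_{v'}(w)\ \ge\ 4^{-n}\qquad\text{for all }w\in A. \]
\end{lemma}

\begin{proof}
For $v,w\in A$, draw an arc from $w$ to $v$ of length $a$ and weight $2^{1-a}$ when $\phi_{v'}(w)=2^{1-a}$. If a walk from $w$ to $v$ has total length $a\le H$, then $w$ contains $v^{(a)}$. Root labels are not repeated, so no closed walk has length between $1$ and $H$.

Consider the walks from $w$ with $i\le 6n$ arcs. The weight of a walk is the product of the weights of its arcs. A walk of length at most $H/2$ repeats no vertex. It is also determined by its vertex set, because two different orderings would give a closed walk of length at most $H$. So these walks have total weight at most $\binom Pi$. The longer walks have total weight at most $P^i2^{i-H/2}\le1$.

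Let $Q$ be the matrix with entries $Q_{wv}=\phi_{v'}(w)/M$. Since $P/M=n$, each entry of $Q^i\mathbf 1$ is at most $n^i/i!+M^{-i}$ for $i\le 6n$. Put $p=\sum_{i=0}^{6n-1}Q^i\mathbf 1$. The entries of $p$ are positive and at most $e^n+2$. The entries of $p-Qp=\mathbf 1-Q^{6n}\mathbf 1$ are at least $1/2$. For $\pi=p/\|p\|_1$, the left side in the lemma is therefore at least $M/(2P(e^n+2))\ge4^{-n}$.
\end{proof}

\subsection{Random Thresholds}

A \emph{mixture} is a function $\gamma+\sum_j\mu_j\phi_{u_j}$ with $0\le\gamma\le4$, $\mu_j\ge0$ and $\sum_j\mu_j\le12$. A function $t:B\to(0,1]$ is \emph{good} for $A\subseteq B$ if, for every mixture $V$, at most $P/4$ members $w\in A$ satisfy $|V(w)-t(w)|\le2\alpha$. Otherwise it is \emph{bad} for $A$. We prove the next lemma in Appendix~\ref{app:random}.

\begin{lemma}\label{lem:thresholds}
Let $K=k^{H+3}$. There is a family $(t_\theta)_{\theta\in\Theta}$ with $|\Theta|=2kK$ such that, for every $A\subseteq B$ with $|A|\le k$, at most $K$ indices $\theta$ have $t_\theta$ bad for $A$.
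\end{lemma}

We can now define the domain:
\[ Y=\{(w,\Lambda):w\in B,\ \Lambda\subseteq\Theta,\ |\Lambda|\le K\}. \]
Call $w$ the \emph{base} of the point $(w,\Lambda)$. Given a $k$-element set $T\subseteq Y$, let $A$ be its set of bases. We define $y_T$ to be the point $(y,\Lambda)$, where $y$ is the parent of $A$ and $\Lambda=\{\theta:t_\theta\text{ is bad for }A\}$.

\subsection{Configurations}

A \emph{unit} is a pair $(u,\mu)$, where $u$ is a tree of height less than $H$ and $0\le\mu\le1/M$ is its weight.

\begin{defn}
A {\bf configuration} consists of
\begin{itemize}
\item an index $\theta\in\Theta$ and a number $\gamma\in[0,4]$;
\item a list of at most $8M$ units, each of weight exactly $1/M$;
\item private weights $z:B\to[0,\infty)$, with sum at most $4$ and support of size at most $P+1$;
\item signs $s:B\to\{-1,+1\}$, and a set $\Sigma\subseteq Y$ of stars.
\end{itemize}
Its {\bf labeling} $g:Y\to\{0,1,*\}$ equals $*$ on $\Sigma$. At any other point $(w,\Lambda)$ it equals $1$ if $\theta\in\Lambda$ or $s(w)=+1$, and it equals $0$ otherwise.
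\end{defn}

Write $t=t_\theta$. A configuration defines the mixture
\[ V=V_0+\sum_{(u,\mu)}\mu\phi_u,\qquad\text{where}\quad V_0=\gamma+\sum_{v\in B}z(v)\phi_{v'}. \]
Let $\widetilde V$ be obtained by making two changes in $V_0$. Round $\gamma$ and each $z(v)$ down to a multiple of $k^{-2}$, and replace the values of $\phi_{v'}$ below $1/k$ by zero. Then $0\le V-\widetilde V\le n^{-2}$. The \emph{default sign} of $w$ is $+1$ if $\widetilde V(w)\ge t(w)$, and $-1$ otherwise. We call $w$ an \emph{exception} if $s(w)$ differs from the default sign.

We control the exceptions and the units with three quantities:
\begin{align*}
\Delta(w)&=s(w)\bigl(t(w)-V(w)\bigr)-Mz(w),\\
\psi(w)&=\exp\Bigl(\lambda s(w)\bigl(t(w)-V_0(w)\bigr)-\lambda Mz(w)\Bigr)\prod_{(u,\mu)}\bigl(1-\lambda s(w)\mu\phi_u(w)\bigr),\\
\cost&=\sum_{(u,\mu)}\mu\,2^{H-\mathrm{height}(u)}.
\end{align*}
Thus $\Delta(w)$ measures how wrong the sign of $w$ is, after a credit for its private weight. The quantity $\psi(w)$ is a version of $e^{\lambda\Delta(w)}$ that is multilinear in the weights of the units. We have $\lambda\mu\le1/n$ for every unit, and $e^{-x-x^2}\le1-x\le e^{-x}$ for $|x|\le1/2$. Hence
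\begin{equation}\label{eq:psi}
e^{\lambda\Delta(w)-8n}\ \le\ \psi(w)\ \le\ e^{\lambda\Delta(w)}.
\end{equation}
The upper bound holds for any finite list of units. If $w$ is not an exception, then $\Delta(w)\le n^{-2}$ and so $\psi(w)\le e$. If $\psi(w)\le8^n$, then $\Delta(w)\le\alpha$.

\begin{defn}
A configuration is {\bf legal} if
\begin{itemize}
\item[(L1)] it has at most $P$ exceptions;
\item[(L2)] $\cost$ plus the sum of $\psi$ over the exceptions is at most $8^n$;
\item[(L3)] its stars have distinct bases, and each such base $w$ has $s(w)=+1$ and $z(w)\ge1/M$.
\end{itemize}
Its {\bf score} is $\gamma+\eta|\Sigma|/(8M)$.
\end{defn}

Let $\G$ consist of the labelings of legal configurations, together with the zero function, which is not such a labeling. The \emph{rank} of a labeling is the supremum of the scores of its legal configurations. Order the labelings by decreasing rank, break ties arbitrarily, and put the zero function last.

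\begin{proof}[Proof of properties 1 and 2 of Theorem~\ref{thm:ordered}]
Condition (L3) gives $|\Sigma|\le4M$, which is property 1. Now fix a set of at most $k^3$ points and describe a labeling on it. The index $\theta$ and the rounded value of $\gamma$ take $O(H\log k)$ bits. By~\eqref{eq:trim}, each of the at most $8M$ units takes $O(H\log k)$ bits. A private term of $\widetilde V$ is either zero on the set or is determined there by its rounded weight and a node of depth at most $1+\log k$ in one of the bases. So each of the at most $P+1$ private terms takes $O(\log^2k)$ bits. The exceptions and stars that affect the set take $O(P\log k)$ bits. The total is $O(n^4\log^2n)$.
\end{proof}

Call $w\in B$ \emph{tight} if $s(w)(V(w)-t(w))\le2\alpha$. Every exception is tight.

\begin{lemma}\label{lem:tight}
Suppose that, in some configuration, $t$ is good for $A$ and $\psi\le8^n$ on $A$. Then $A$ has at most $P/2$ tight members.
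\end{lemma}

\begin{proof}
At most $4M/\alpha=P/5$ members have $Mz(w)>\alpha$. Since $\Delta\le\alpha$ on $A$, every other tight member has $|V(w)-t(w)|\le2\alpha$. There are at most $P/4$ of these.
\end{proof}

\subsection{Improving a Configuration}

\begin{proof}[Proof of property 3 of Theorem~\ref{thm:ordered}]
Let $A$ be the set of bases of $T$, and let $y$ be its parent.

Suppose first that $g$ is the zero function. Since $|\Theta|>kK$, some $\theta$ lies in none of the sets $\Lambda$ occurring in $T$. Take $\gamma=0$, no units, and the single private weight $z(y)=1/M$. Put $\Sigma=\{y_T\}$ and $s(y)=+1$, and use default signs elsewhere. This configuration is legal because $\Delta(y)\le0$. By (P1), its labeling is zero on $T$.

For any other $g$ with $g(y_T)=0$, take a legal configuration of $g$ whose score is less than $\eta/(8M)$ below the rank of $g$. It suffices to raise the score by at least $\eta/(8M)$, while keeping legality and the labels on $T$, and making $y_T$ a star. Since $g(y_T)=0$, we know that $s(y)=-1$ and that $t$ is good for $A$.

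\medskip\noindent\textbf{Case 1: $V(y)\ge3$.}
Here $y$ is an exception, so $\Delta(y)\le\alpha$. This gives $Mz(y)\ge1$. Change $s(y)$ to its default value $+1$ and add $y_T$ to $\Sigma$. The new configuration is as required.

\medskip\noindent\textbf{Case 2: $V(y)<3$.}
Let $A_1$ consist of the tight members of $A$ and the bases of $\Sigma\cap T$. By Lemma~\ref{lem:tight}, $|A_1|\le P/2+4M\le P$. We keep $\theta$ and the signs on $A$ fixed, and proceed in five steps. Until the last step, the units may have weights below $1/M$ and their number is unrestricted. We track the potential
\[ \Phi=\cost+\sum_{w\in A}\psi(w), \]
which starts out at most $8^n+ek$.

\smallskip\noindent\emph{Step 1: release.}
For every $v\notin A_1$, replace the private weight $z(v)$ by units with tree $v'$ and total weight $z(v)$. The function $V$ does not change, and $\cost$ grows by at most $8$. Since $1-x\le e^{-x}$, the values of $\psi$ on $A_1$ do not grow. By (P2), the remaining private weight is at most $V(y)<3$.

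\smallskip\noindent\emph{Step 2: trim.}
Delete the units whose functions vanish on $A$. Replace each other unit $(u,\mu)$ by $(u^{(i)},2^{-i}\mu)$, with $i$ as in~\eqref{eq:trim}. This changes neither $V$ nor $\psi$ on $A$, and it does not raise $\cost$. If $u^{(i)}$ has positive height, then (P3) gives $2^{-i}\mu\le2\mu\phi_u(y)$. These units therefore have total weight at most $6$. The units of height zero have total weight at most $2^{-H}\cost\le1$. So the units now have total weight at most $7$.

\smallskip\noindent\emph{Step 3: gain a margin.}
If $A_1$ is nonempty, take $\pi$ from Lemma~\ref{lem:margin} for $A_1$ and add $\alpha\pi$ to $z$. For each $w\in A_1$, whatever its sign, $\psi(w)$ is multiplied by at most $\exp(-\lambda\alpha4^{-n})$.

\smallskip\noindent\emph{Step 4: spend the margin.}
Add $\eta$ to $\gamma$, and multiply the weight of every unit by $1-\eta$. This multiplies $\cost$ by $1-\eta$, and it multiplies each $\psi(w)$ by at most $\exp(\lambda\eta+2\cdot7\lambda\eta)$. As $\alpha4^{-n}$ is much larger than $\eta$, Steps 3 and 4 together multiply $\psi$ on $A_1$ by at most $1-\eta$. They change $V$ by at most $\alpha+8\eta\le2\alpha$. The members of $A\setminus A_1$ were not tight, so they still have $\Delta\le0$ and $\psi\le1$. Consequently
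\[ \Phi\ \le\ (1-\eta)(8^n+ek+8)+k\ \le\ (1-\eta/2)8^n. \]

\smallskip\noindent\emph{Step 5: round.}
Independently for each unit $(u,\mu)$, raise its weight to $1/M$ with probability $M\mu$ and delete it otherwise. By multilinearity the expectation of $\Phi$ equals its current value. Markov's inequality gives $\Phi\le8^n-1$ with probability at least $\eta/4$. The expected number of surviving units is at most $7M$. By the Chernoff bound, this number exceeds $8M$ with probability at most $e^{-M/21}<\eta/4$. Fix an outcome with $\Phi\le8^n-1$ and at most $8M$ units.

\smallskip
Finally, set $z(y)=1/M$ and $s(y)=+1$. Use default signs outside $A\cup\{y\}$, and replace $\Sigma$ by $(\Sigma\cap T)\cup\{y_T\}$. By (P1) this does not affect $\psi$ on $A$.

We have $\gamma\le4$. The private weights have sum at most $3+\alpha+1/M\le4$ and support in $A_1\cup\{y\}$. So we have a configuration. Since $\Delta(y)\le0$, we have $\psi(y)\le1$, and (L2) follows. Lemma~\ref{lem:tight} gives (L1). The private weights on $A_1$ never decreased, which gives (L3). The labels on $T$ are unchanged, and the score has grown by at least $\eta-4M\eta/(8M)=\eta/2$.
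\end{proof}

\section{From Ordered Classes to Measurable Schemes}\label{sec:borel}

We now prove Theorem~\ref{thm:main}. Fix $n$, $k$, $Y$ and $\G$ from Theorem~\ref{thm:ordered}, and call the members of $\G$ \emph{states}. Put $r=k+3$. Conflicts between samples will come from the following lemma, proved in Appendix~\ref{app:random}.

\begin{lemma}\label{lem:lines}
Let $m$ be a prime that is sufficiently large in terms of $r$. Let $(\ell_i)_{i\in\Z_q}$ list the $q\ge m^{2r-2}$ affine lines of $\F_m^r$. There are patterns $p_i:\ell_i\to\{0,1\}$ such that every function $\F_m^r\to\{0,1\}$ extends at most $m^r$ of them.
\end{lemma}

\noindent
Fix such a prime $m$ until Section~\ref{sec:final}.

\subsection{Regions and Their Tree Models}

Let $\Gamma$ be the free group with one generator for each $k$-element set $T\subseteq Y$. We denote the generator by $T$ as well. Let $\Omega$ be the profinite completion of $\Gamma$. It is a compact metrizable group in which $\Gamma$ is dense, and it has a Haar probability measure that is invariant under translations on both sides. For $y\in Y$, let $\chi_y:\Omega\to\Z_q$ be the continuous homomorphism that sends $T$ to $1$ if $y_T=y$, and to $0$ otherwise.

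Each $y\in Y$ gives two \emph{types}, each with a subgroup of $\Gamma$. The \emph{block type} of $y$ has the subgroup generated by the sets $T$ with $y\in T$. The \emph{cluster type} of $y$ has the subgroup generated by the sets $T$ with $y\in T\cup\{y_T\}$. Write $\Gamma_\sigma$ for the subgroup of a type $\sigma$.

A \emph{region} of type $\sigma$ is a left coset in $\Omega$ of the closure of $\Gamma_\sigma$, tagged with its type. Regions are called \emph{$y$-blocks} or \emph{$y$-clusters} according to their type. Each $y$-cluster is a union of $y$-blocks, and $\chi_y$ is constant on each $y$-block.

The \emph{value} of a state $g$ at a $y$-block is $g(y)$. Its value at a $y$-cluster is $1$ if $g(y)=1$, and $0$ otherwise. The value depends only on the type. Let $D_T$ be the set of types $\sigma$ with $T\in\Gamma_\sigma$. It consists of both types of every member of $T$, and the cluster type of $y_T$. Property 3 of Theorem~\ref{thm:ordered} now gives:
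\begin{equation}\label{eq:first}
\text{if $g$ is the first state with given values on a subset of $D_T$, then $g(y_T)\ne0$.}
\end{equation}

The Cayley graph of $\Gamma$, with edges $\{x,xT\}$, is a tree. Each left coset of $\Gamma_\sigma$ in $\Gamma$ is a subtree. The next lemma says that finitely many regions always look like such subtrees. We derive it from the Herwig--Lascar theorem in Appendix~\ref{app:model}.

\begin{lemma}\label{lem:model}
Let $\cR$ be a finite set of regions, let $\Omega_0\subseteq\Omega$ be finite, and let $N$ be an open normal subgroup of $\Omega$. One can assign to each $v\in\cR$, of type $\sigma$, a left coset $v^\circ$ of $\Gamma_\sigma$ in $\Gamma$, and to each $\omega\in\Omega_0$ a node $x_\omega\in\Gamma$, so that
\[ v^\circ\cap w^\circ\ne\emptyset\iff v\cap w\ne\emptyset,\qquad x_\omega\in v^\circ\iff\omega\in v,\qquad v^\circ\subseteq vN. \]
\end{lemma}

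We call such an assignment a \emph{model} of $\cR$. We always take $N$ inside the kernels of all the maps $\chi_y$, and we put in $\Omega_0$ the elements under discussion. Finitely many pairwise intersecting subtrees share a node. Shrinking $N$ and using compactness, we see that finitely many pairwise intersecting regions share an element.

\subsection{Labeling the Regions}

Fix a \emph{root} $\omega\in\Omega$, and let $v$ be a region that does not contain it. An \emph{approach} to $v$ is a sequence of regions $w_0,\ldots,w_j$, with $j\ge0$, such that $\omega\in w_0$, consecutive terms intersect, and $w_j$ is the only term that meets $v$. Let $\sep_\omega(v)$ be the set of last terms of approaches to $v$. If $\omega\in v$, put $\sep_\omega(v)=\emptyset$.

We label the regions recursively. If $\omega\in v$, then $\lab_\omega(v)=0$. Otherwise, take the first state whose value at every $w\in\sep_\omega(v)$ is $\lab_\omega(w)$, and let $\lab_\omega(v)$ be its value at $v$.

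To justify this definition we compare it with a simpler process. Take a model of a finite set $\cR$. Say that $v\in\cR$ \emph{covers} an edge if $v^\circ$ contains both ends of the edge. The regions that cover an edge $\{x,xT\}$ have distinct types, all in $D_T$. We assign a state $g_x$ to each node $x$. The node $x_\omega$ gets the zero state. When we cross an edge away from $x_\omega$, the new state is the first state that has the same values as the old one at all regions covering the edge. Then the value of $g_x$ at $v$ is the same for all $x\in v^\circ$.

The \emph{gate} of $v$ is the node of $v^\circ$ nearest to $x_\omega$. If $\omega\notin v$, the \emph{critical edge} of $v$ is the first edge on the path from $x_\omega$ to the gate that is covered only by regions meeting $v$. Such an edge exists, since the last edge of the path qualifies.

\begin{lemma}\label{lem:critical}
Let $v\in\cR$ with $\omega\notin v$. The regions covering the critical edge of $v$ are exactly the last terms of the approaches to $v$ that lie in $\cR$. The state does not change between the far end of the critical edge and the gate of $v$.
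\end{lemma}

\begin{proof}
Each earlier edge on the path is covered by a region that misses $v$. These regions, followed by any region covering the critical edge, form an approach. Conversely, the subtrees of an approach connect $x_\omega$ to $v^\circ$, so one of its terms covers the critical edge. That term meets $v$, so it is the last one.

A region covering the critical edge meets $v$, so it covers all later edges up to the gate. The state at the far end of the critical edge is the first one with its values at these regions. It remains the first when more of its values are prescribed.
\end{proof}

\begin{lemma}\label{lem:labels}
The labels are well defined, and $\lab_\omega(v)$ is a Borel function of $(\omega,v)$. For every $\omega$ and $v$ there is a finite set of regions such that, in every model of a finite superset, $\lab_\omega(v)$ is the value of $g_x$ at $v$ for all $x\in v^\circ$.
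\end{lemma}

\begin{proof}
Any finitely many approaches lie in a common finite set $\cR$. Lemma~\ref{lem:critical} therefore shows that $\sep_\omega(v)$ has at most $2k+1$ members and that they intersect pairwise.

Suppose there is an infinite sequence with $v_{i+1}\in\sep_\omega(v_i)$ for all $i$. Fix an approach $W_i$ to $v_i$ that ends in $v_{i+1}$. Given $i<j$, take a model containing $v_i$ and $W_i,\ldots,W_{j-1}$. For $i\le l<j$, the region $v_{l+1}$ covers the critical edge of $v_l$, so its gate precedes that edge. It follows that the critical edge of $v_j$ lies on the path from $x_\omega$ to the gate of $v_{i+1}$. Some term of $W_i$ other than the last covers this edge. This term belongs to $\sep_\omega(v_j)$ and misses $v_i$.

Now let $J$ be an infinite set of indices such that the sets $\sep_\omega(v_j)$, $j\in J$, have $a$ common members. Pick $i\in J$. By the pigeonhole principle, one term of $W_i$ that misses $v_i$ belongs to $\sep_\omega(v_j)$ for infinitely many $j\in J$. It differs from the $a$ common members, since they all meet $v_i$. Starting from $a=0$ and repeating, we exceed the bound $2k+1$. So there is no infinite sequence.

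By K\"onig's lemma, iterating $\sep_\omega$ from $v$ reaches only finitely many regions. Take these regions, including $v$, together with one approach for each member of each of their sets $\sep_\omega$. In any model containing all of them, Lemma~\ref{lem:critical} and induction show that the recursion is well defined and agrees with the states $g_x$.

The regions form a compact metrizable space in which intersection and membership are closed relations. The relation $w\in\sep_\omega(v)$ is a countable union of projections of locally closed sets, so it is $\sigma$-compact. Its sections are finite. By the Lusin--Novikov theorem~\cite[Theorem 18.10]{Kechris}, the members of $\sep_\omega(v)$ can be listed by Borel functions of $(\omega,v)$. Induction on the depth of the recursion shows that the labels are Borel.
\end{proof}

Below, a statement holds \emph{in all large models} if it holds in every model containing some fixed finite set of regions. A \emph{zero block} is a block with label $0$.

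\begin{lemma}\label{lem:blocks}
Fix a root $\omega$ and a $y$-cluster $v$.
\begin{enumerate}
\item For each $\xi\in\Omega$, the labels of the regions containing $\xi$ are the values of a single state.
\item The cluster $v$ contains at most one zero block, and it contains none if $\lab_\omega(v)=1$.
\item In all large models the following holds, where $x$ is the gate of $v$. The cluster $v$ contains a zero block if and only if $g_x(y)=0$, and in that case $\chi_y$ equals $\chi_y(x)$ on this block.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, use the state at $x_\xi$ in a large model. Applied to an element of a zero block in $v$, it shows that $\lab_\omega(v)=0$.

Let $b\subseteq v$ be a zero block. In a large model we have $b^\circ\subseteq v^\circ$, and we claim that $x\in b^\circ$. Otherwise the last edge on the path to the gate of $b$ is covered by $v$ but not by $b$. Its generator $T$ then has $y_T=y$. By~\eqref{eq:first}, the state at the gate of $b$ is nonzero at $y$, a contradiction. The claim gives the second item, since distinct $y$-blocks are disjoint. It also shows that $g_x(y)=0$ and that $\chi_y$ equals $\chi_y(x)$ on $b$.

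It remains to find a block in $v$ whose label is $g_x(y)$ in all large models. If $\omega\in v$, take the $y$-block of $\omega$. Otherwise, $v$ and the members of $\sep_\omega(v)$ intersect pairwise, so they share an element. Let $b$ be the $y$-block of this element. Every region that misses $v$ misses $b$, and every member of $\sep_\omega(v)$ meets $b$. So $b$ and $v$ have the same critical edge. By Lemma~\ref{lem:critical}, their gates have the same state.
\end{proof}

\subsection{The Class and Its VC Dimension}

Let $X_m$ be the set of pairs $(v,a)$, where $v$ is a cluster and $a\in\F_m^r$. For $\omega\in\Omega$ we define a concept $h_\omega$ on $X_m$. If the $y$-cluster $v$ contains a zero block on which $\chi_y=i$, put $h_\omega(v,a)=p_i(a)$ for $a\in\ell_i$. In all other cases put $h_\omega(v,a)=1$. Zero blocks are unique within clusters, and injective Borel images of Borel sets are Borel. Hence $\{h_\omega:\omega\in\Omega\}$ is a Borel class.

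\begin{lemma}\label{lem:vc}
The concepts $h_\omega$ realize $2^{O(n^4\log^2n)}$ patterns on any nonempty $U\subseteq X_m$ with $|U|\le k$. The bound does not depend on $m$.
\end{lemma}

\begin{proof}
Choose finitely many roots that realize all the patterns. Take one model in which item 3 of Lemma~\ref{lem:blocks} holds for all these roots and all clusters occurring in $U$. For each such cluster $v$, mark a node $x_v\in v^\circ$. Consider the smallest subtree containing the marked nodes. The marked nodes and the branching nodes cut it into fewer than $2k$ paths, where a single node counts as a path.

Fix one of these paths, and consider the roots whose nearest node in the subtree lies on it. For each cluster $v$ there is an end $e$ of the path through which all these roots reach $x_v$. For each end $e$, we count the patterns on the clusters assigned to it.

First consider the clusters with $e\notin v^\circ$. The gate of such a cluster lies on the path from $e$ to $x_v$ and does not depend on the root. The state at the gate is determined by the restriction of $g_e$ to $T\cup\{y_T\}$, where $T$ is the generator of the first edge of that path. By item 3 of Lemma~\ref{lem:blocks}, the pattern on all these clusters is determined by the restriction of $g_e$ to a fixed set of at most $k(k+1)$ points.

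Now consider the clusters with $e\in v^\circ$. They intersect pairwise, so we may fix an element $\xi$ that they share. For a given root, let $g$ be a state as in item 1 of Lemma~\ref{lem:blocks} for $\xi$. Let $v$ be a $y$-cluster containing $\xi$. If $g(y)=1$, then $v$ has no zero block. If $g(y)=0$, then its zero block is the $y$-block of $\xi$. So the restriction of $g$ to a fixed set of at most $k$ points determines the pattern, except on the at most $4n^3$ clusters with $g(y)=*$. On each of those there are at most $(k+1)^2$ patterns, because two zeros determine the line.

By property 2 of Theorem~\ref{thm:ordered}, the total number of patterns is at most
\[ 2k\cdot\bigl(2^{O(n^4\log^2n)}\bigr)^4\cdot(k+1)^{16n^3}=2^{O(n^4\log^2n)}.\qedhere \]
\end{proof}

\subsection{The Lower Bound}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the disjoint union of the spaces $X_m$ over all large primes $m$, and identify it with a Borel subset of $[0,1]$. Let $C$ consist of the concepts $h_\omega$ for all $m$, each extended by $1$ outside its own $X_m$. This is a Borel class. A shattered set has the zero pattern, so it lies in a single $X_m$. On such a set the concepts of other primes add at most one pattern. Since $k$ is much larger than $n^4\log^2n$, Lemma~\ref{lem:vc} shows that $C$ has VC dimension $O(n^4\log^2n)$.

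Suppose $C$ has a measurable scheme of size $k$ with message set $I$. Fix a large prime $m$, and an ordering of the points on each line. For $\omega\in\Omega$, let $v_y(\omega)$ be its $y$-cluster. Let $S_\omega$ be the restriction of $h_\omega$ to
\[ \bigcup_{y\in Y}\{v_y(\omega)\}\times\ell_{\chi_y(\omega)}. \]
The blocks containing $\omega$ are zero blocks, so the part of $S_\omega$ indexed by $y$ carries the pattern $p_{\chi_y(\omega)}$.

A \emph{key} is a message together with a sequence of at most $k$ pairs $(y,j)\in Y\times[m]$. The pair $(y,j)$ selects the $j$th example in the part of $S_\omega$ indexed by $y$. There are at most $|I|(m|Y|+1)^k$ keys. For a fixed key, let $E$ be the set of $\omega$ for which the reconstruction from that key agrees with $S_\omega$. The selected examples depend continuously on $\omega$, so $E$ is Haar measurable. This is the only place where we use the measurability of the scheme.

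Choose a $k$-element set $T$ containing every $y$ that occurs in the key. Fix $\omega$, and consider
\[ \omega,\ \omega T,\ \ldots,\ \omega T^{q-1}. \]
For $y\in T$, these elements have the same cluster $v_y$ and the same value of $\chi_y$. The key therefore selects the same examples from all $q$ samples, and the reconstruction returns the same function. These elements also have the same cluster $v_{y_T}$, while $\chi_{y_T}$ runs through all of $\Z_q$. By Lemma~\ref{lem:lines}, at most $m^r$ of them lie in $E$. Averaging over $\omega$ shows that $E$ has measure at most
\[ m^r/q\ \le\ m^{2-r}\ =\ m^{-k-1}. \]
The sets $E$ of all the keys cover $\Omega$. Hence $|I|(m|Y|+1)^k\ge m^{k+1}$, which fails for large $m$.

Thus every measurable scheme has size greater than $\lfloor n^5/3000\rfloor$. Given $d$, take $n$ to be a small constant times $(d/\log^2d)^{1/4}$. The theorem follows.
\end{proof}

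\section{Conclusion}

We showed that measurable compression can require polynomially more examples than the VC dimension, whatever finite side information is allowed. The same bound holds on finite classes for majority votes of representatives under a worst-case order. If the sample compression conjecture is true, then on some Borel classes every linear-size scheme is non-measurable.

\subsection{Open Directions}

The main question is whether the lower bound holds for finite classes. For fixed $m$, our concepts are translates of one Borel function on the compact space $X_m$. If this function could be replaced by a continuous one, with the same samples and a comparable VC dimension, then the class would descend to a finite quotient of $\Omega$. The averaging argument would then apply to every scheme and refute the conjecture in full. We do not know how to make this replacement.

For majority votes of representatives, the correct exponent lies between $5/4$ and $2$. Our loss comes from storing $n^3$ units of about $n$ bits each, which we need in order to control the rounding error. Can a cheaper rounding give a nearly quadratic lower bound?

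\begin{thebibliography}{99}\small

\bibitem{Anb} Y. Anbalagan, H. Huang, S. Lovett, S. Norin, A. Vetta and H. Wu. Large supports are required for well-supported Nash equilibria. APPROX/RANDOM, 2015.

\bibitem{ABO} K. Auinger, J. Bitterlich and M. Otto. Finite approximation of free groups II: the theorems of Ash, Herwig--Lascar and Ribes--Zalesskii, revisited and strengthened. arXiv:2507.11685.

\bibitem{BL} S. Ben-David and A. Litman. Combinatorial variability of Vapnik--Chervonenkis classes with applications to sample compression schemes. \emph{Discrete Appl. Math.} 86, 1998.

\bibitem{BCIM} F. Benevides, A. da Cunha, A. Ibiapina and R. Fernandes Moura. Quadratic lower bounds for recursive teaching, no-clash teaching and stable sample compression. arXiv:2612.21318.

\bibitem{Cai} Y. Cai, V. Gupta, Y. Jiang, C. Liaw, A. Mehta, S. Moran, G. Velegkas, D. Wang and M. K. Warmuth. Near-quadratic sample compression for all VC classes. arXiv:2611.25011.

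\bibitem{FW} S. Floyd and M. K. Warmuth. Sample compression, learnability, and the Vapnik--Chervonenkis dimension. \emph{Machine Learning} 21, 1995.

\bibitem{HS1} S. Hanneke and A. Shaeiri. Refuting the RTD, NCTD, and stable sample compression conjectures. arXiv:2612.23478.

\bibitem{HS2} S. Hanneke and A. Shaeiri. Proper sample compression requires exponential size. arXiv:2612.44200.

\bibitem{HL} B. Herwig and D. Lascar. Extending partial automorphisms and the profinite topology on free groups. \emph{Trans. Amer. Math. Soc.} 352, 2000.

\bibitem{Kechris} A. S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{KST} A. S. Kechris, S. Solecki and S. Todorcevic. Borel chromatic numbers. \emph{Adv. Math.} 141, 1999.

\bibitem{LW} N. Littlestone and M. K. Warmuth. Relating data compression and learnability. Manuscript, 1986.

\bibitem{Marks} A. S. Marks. A determinacy approach to Borel combinatorics. \emph{J. Amer. Math. Soc.} 29, 2016.

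\bibitem{MR} S. Moran and C. Rashtchian. Shattered sets and the Hilbert function. arXiv:1511.08245.

\bibitem{MW} S. Moran and M. K. Warmuth. Labeled compression schemes for extremal classes. ALT, 2016.

\bibitem{MY} S. Moran and A. Yehudayoff. Sample compression schemes for VC classes. \emph{J. ACM} 63, 2016.

\bibitem{Otto} M. Otto. Highly acyclic groups, hypergraph covers, and the guarded fragment. \emph{J. ACM} 59, 2012.

\bibitem{Pisier} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, 1980--81.

\bibitem{Solovay} R. M. Solovay. A model of set-theory in which every set of reals is Lebesgue measurable. \emph{Ann. of Math.} 92, 1970.

\bibitem{War} M. K. Warmuth. Compressing to VC dimension many points. COLT, 2003.

\end{thebibliography}

\appendix

\section{Two Random Constructions}\label{app:random}

\begin{proof}[Proof of Lemma~\ref{lem:thresholds}]
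Choose all values $t_\theta(w)$ independently and uniformly from $(0,1]$. Fix a nonempty $A$ with $|A|\le k$.

We first approximate the mixtures on $A$ by Maurey's argument. The nonconstant part of a mixture is $12$ times the expectation of a random function that is either some $\phi_u$ or zero. By Hoeffding's inequality and a union bound, $12$ times the average of some $O(n^2\log n)$ such functions is within $\alpha/2$ of it everywhere on $A$. Round $\gamma$ to a multiple of $\alpha/2$. By the count following~\eqref{eq:trim}, a fixed family of $2^{O(n^3\log^3n)}$ functions approximates every mixture on $A$ to within $\alpha$.

Take one function in this family. The expected number of $w\in A$ at which it is within $3\alpha$ of $t_\theta(w)$ is at most $6\alpha k\le P/25$. This number exceeds $P/4$ with probability at most $(4e/25)^{P/4}\le2^{-P/4}$. So $t_\theta$ is bad for $A$ with probability at most $2^{-P/8}$. The probability that at least $K$ indices are bad for $A$ is at most
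\[ \binom{2kK}{K}2^{-PK/8}\ \le\ \bigl(2ek\,2^{-P/8}\bigr)^K\ <\ 2^{-K}. \]
Finally, $|B|\le2^{k^{H+2}}$, so there are at most $|B|^k\le2^K$ choices of $A$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lines}]
There are $q=m^{r-1}(m^r-1)/(m-1)$ lines, so $m^{2r-2}\le q\le m^{2r}$. Choose the patterns independently and uniformly. A fixed function extends at least $m^r$ of them with probability at most $(q2^{-m})^{m^r}$. For large $m$ this is less than $2^{-m^r}$, and there are $2^{m^r}$ functions.
\end{proof}

\section{Existence of Tree Models}\label{app:model}

We use the following special case of the group-theoretic Herwig--Lascar theorem.

\begin{theorem}[{\cite[Theorem 3.3]{HL}}]\label{thm:HL}
Let $L_1,\ldots,L_j$ be finitely generated subgroups of a finitely generated free group $\Gamma$. Consider a finite system of equations of the forms $xL_i=x'L_i$ and $xL_i=aL_i$, where $x,x'$ are unknowns and $a\in\Gamma$. Suppose the system has a solution in $\Gamma$ whenever each $L_i$ is replaced by a subgroup of finite index containing it. Then the system has a solution in $\Gamma$.
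\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
Enlarge $\Omega_0$ so that it meets every region in $\cR$ and every nonempty intersection of two of them. Regions are compact, so we may shrink $N$ until two conditions hold. Disjoint $v,w\in\cR$ have disjoint $vN$ and $wN$, and each $\omega\in\Omega_0\setminus v$ lies outside $vN$.

Introduce an unknown $x_\omega$ for each $\omega\in\Omega_0$, and fix $a_\omega\in\Gamma\cap\omega N$. Impose the equations
\begin{align*}
x_\omega(N\cap\Gamma)&=a_\omega(N\cap\Gamma)&&\text{for all }\omega\in\Omega_0,\\
x_\omega\Gamma_\sigma&=x_\xi\Gamma_\sigma&&\text{whenever $\omega,\xi\in\Omega_0$ lie in the same region of type $\sigma$.}
\end{align*}
All these subgroups are finitely generated. Suppose they are replaced by larger subgroups of finite index. Choose an open normal subgroup $N'\subseteq N$ such that $N'\cap\Gamma$ lies in all the replacements. Then any choice of $x_\omega\in\Gamma\cap\omega N'$ solves the relaxed system. By Theorem~\ref{thm:HL}, the original system has a solution.

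For $v\in\cR$ of type $\sigma$, put $v^\circ=x_\omega\Gamma_\sigma$, where $\omega$ is any element of $v\cap\Omega_0$. The second family of equations shows that $v^\circ$ is well defined, and that memberships and nonempty intersections are preserved. The first family gives $x_\omega\in\omega N$ and $v^\circ\subseteq vN$. By the choice of $N$, no new memberships or intersections appear.
\end{proof}

\end{document}
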